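# Rigidity of divisible domains in flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=G/P$ be a flag manifold of a simple Lie group, other than a real projective space. We prove that a bounded convex domain in an affine chart of $X$ with cocompact automorphism group is a symmetric space in its standard realization. This proves conjectures of Zimmer and of van Limbeek and Zimmer. We also prove two results without convexity. In real rank at least two, bounded domains with cocompact automorphism group exist only if $P$ has abelian unipotent radical. If moreover the root defining $P$ has multiplicity one, every such domain is standard.

## 1. Introduction

Let $G$ be a connected noncompact simple Lie group with trivial center, $P$ a proper parabolic subgroup, and $X=G/P$. An *affine chart* of $X$ is a translate of the big Bruhat cell, with exponential coordinates. For a domain (a nonempty connected open set) $\Omega\subset X$, put $\operatorname{Aut}(\Omega)=\{g\in G:g\Omega=\Omega\}$. We call $\Omega$

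- *proper* if it is bounded in an affine chart;
- *convex* if it is bounded and convex in an affine chart;
- *divisible* if a discrete subgroup of $\operatorname{Aut}(\Omega)$ acts cocompactly on it;
- *almost-homogeneous* if every boundary point is a limit of points $\gamma_ky_k$, with $\gamma_k\in\operatorname{Aut}(\Omega)$ and $y_k$ in a compact subset of $\Omega$.

If $\operatorname{Aut}(\Omega)$ acts cocompactly, then $\Omega$ is almost-homogeneous.

We say that $X$ is a *real projective space* if $(G,X)\cong(\mathrm{PSL}_n(\mathbb R),\mathbb P(\mathbb R^n))$. These spaces contain many nonhomogeneous divisible convex domains [Be2]. Zimmer [Z1] found that complex projective space is far more rigid, which led to the following conjectures.

**Conjecture 1** (Zimmer [Z3, Conjecture 2.6]). If $X$ is not a real projective space, every convex divisible domain in $X$ is homogeneous.

**Conjecture 2** (van Limbeek–Zimmer [LZ, §1.1]). For $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ and $p,q>1$, every convex divisible domain in $\mathrm{Gr}_p(\mathbb K^{p+q})$ is symmetric.

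The expected examples are due to Nagano [N]. Call $X$ a *Nagano space* if $P$ has abelian unipotent radical. Then $P$ is defined by a single restricted simple root $\alpha$. The Lie algebra $\mathfrak g=\mathfrak g^{-1}\oplus\mathfrak g^0\oplus\mathfrak g^1$ is graded by the eigenvalues of an element $E$, and $P$ has Lie algebra $\mathfrak g^0\oplus\mathfrak g^1$. Let $\sigma$ be a Cartan involution with $\sigma E=-E$. Consider the orbit of the base point under the connected group with Lie algebra
$$(\mathfrak g^0)^\sigma\oplus\{Y-\sigma Y:Y\in\mathfrak g^{-1}\}.\tag{1}$$
This orbit is a convex divisible domain, and it is the noncompact dual of the compact symmetric space $X$. We call it and its $G$-translates *standard domains*. In $\mathrm{Gr}_p(\mathbb K^{p+q})$, a standard domain is the set of positive definite $p$-planes for a Hermitian form of signature $(p,q)$.

A Nagano space is of *real type* if $\dim\mathfrak g_\alpha=1$. The real-type spaces are the real Grassmannians, the Einstein universes, the Shilov boundaries of tube type, the groups $\mathrm{SO}(n)$, and the Nagano spaces of $E_{6(6)}$ and $E_{7(7)}$.

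### Previous results

- Frankel's theorem [F] gives Conjecture 1 for complex $G$.
- Van Limbeek and Zimmer [LZ] proved it for $\mathrm{Gr}_p(\mathbb R^{2p})$.
- Zimmer [Z1, Z2] proved rigidity in complex and quaternionic projective space for domains with $C^1$ boundary.
- Zimmer [Z3] showed that no proper domain has cocompact automorphism group when $P$ is not maximal.
- Galiay [G1] and Chalumeau–Galiay [CG] proved that proper almost-homogeneous domains are standard in Shilov boundaries of tube type and in Einstein universes, respectively.

Galiay [G2, §§1.3–1.4] formulates a stronger conjecture without convexity. It says that proper almost-homogeneous domains exist only in Nagano spaces, and that they are standard except in real projective spaces and conformal spheres. She lists the real Grassmannians among the open cases, even for divisible domains.

### Results

**Theorem A.** *Suppose that $X$ is not a real projective space, and let $\Omega\subset X$ be a convex almost-homogeneous domain. Then $X$ is a Nagano space and $\Omega$ is a standard domain. In particular, Conjectures 1 and 2 are true.*

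**Theorem B.** *Suppose that $G$ has real rank at least $2$ and that $X$ is not a real projective space. Let $\Omega\subset X$ be a proper almost-homogeneous domain, not assumed convex.*

1. *$X$ is a Nagano space.*
2. *If $X$ is of real type, then $\Omega$ is a standard domain.*

Theorem B classifies the proper almost-homogeneous domains in every flag manifold of every split simple group, apart from real projective spaces. For example, for all $p,q\ge2$ the symmetric space of $\mathrm{SO}(p,q)$ is the only proper divisible domain in $\mathrm{Gr}_p(\mathbb R^{p+q})$, up to translation. The rank hypothesis in part 1 is necessary (Remark 4.1).

**Corollary C.** *Let $G$ and $X$ be as in Theorem B, and let $M$ be a closed connected $(G,X)$-manifold whose developing image is bounded in an affine chart. Then $X$ is a Nagano space. If $X$ is of real type, then $M$ is the quotient of a standard domain by a cocompact lattice.*

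We do not remove the convexity hypothesis in real rank one, or for Nagano spaces that are not of real type. For divisible domains in complex Nagano spaces, such a result has been announced by Galiay and Tholozan [G2, §1.4].

### Method

The Killing form identifies each cotangent space of $X$ with a subspace of $\mathfrak g$. Let $\mathfrak m\subset\mathfrak g$ be the span of the conormals to $\partial\Omega$ at points where a ball touches the boundary from inside. By a theorem of Bony, $\mathfrak m^\perp$ is the Lie algebra of $\operatorname{Aut}(\Omega)$. The main step is to prove $[\mathfrak m,\mathfrak m]\subset\mathfrak m^\perp$, so that brackets of conormals are infinitesimal automorphisms. In real type this comes from a Perron–Frobenius argument that fails only for real projective space.

Some ingredients are borrowed. Dual domains, Plücker embeddings, lines (also called photons or Helgason spheres) and linear limits of automorphisms are used in [Z1, Z3, LZ, G1, G2]. Obtaining translations from half-planes in a convex domain goes back to Frankel [F]. Positivity of eigenvalues is used as an obstruction to invariant cones in [Be1]. Identity (3) below is the basic identity for extremal elements [CSUW].

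## 2. Flag manifolds

We use standard structure theory, for which see [K]. Let $B$ be the Killing form. Fix a Cartan subspace $\mathfrak a$, restricted root spaces $\mathfrak g_\beta$, simple roots $\Delta$, the highest root $\theta$, and the minimal parabolic subgroup $P_0$. The representation theory of $\mathfrak{sl}_2$ gives the following.

**(R)** If $\beta,\delta,\beta+\delta$ are roots and $0\ne v\in\mathfrak g_\beta$, then $\operatorname{ad}v:\mathfrak g_\delta\to\mathfrak g_{\beta+\delta}$ is nonzero. It is onto if $\langle\delta,\beta^\vee\rangle\ge-1$.

The group $P$ corresponds to a nonempty set $\Theta\subset\Delta$. The *degree* of a root is the sum of its coefficients on $\Theta$. This gives a grading $\mathfrak g=\bigoplus\mathfrak g^j$ for which $P$ has Lie algebra $\mathfrak g^{\ge0}$. Let $P^-$ be the opposite parabolic subgroup, $L=P\cap P^-$, and $X^-=G/P^-$. The base points are $o\in X$ and $o^-\in X^-$.

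For a point $x$ of $X$ or $X^-$, let $P_x$ be its stabilizer, $\mathfrak p_x$ the Lie algebra of $P_x$, and $\mathfrak n_x=\mathfrak p_x^\perp$ the nilradical. We identify
$$T_xX=\mathfrak g/\mathfrak p_x,\qquad T_x^*X=\mathfrak n_x.$$
Points $x\in X$ and $\xi\in X^-$ are *transverse* if $\mathfrak n_x\cap\mathfrak n_\xi=0$. The transverse pairs form the $G$-orbit of $(o,o^-)$. The affine charts are the sets $\mathbb A_\xi$ of points transverse to $\xi$, and $\exp\mathfrak n_\xi$ acts simply transitively on $\mathbb A_\xi$. Define $\mathbb A_x\subset X^-$ in the same way.

The subspace $\mathfrak g^{-1}$ defines a $G$-invariant, bracket-generating distribution $\mathcal H$ on $X$. Its annihilator at $o$ is $\mathfrak g^{\ge2}$.

For $\alpha\in\Theta$, let $G_\alpha$ be the rank one subgroup generated by $\mathfrak g_{\pm\alpha}$, let $w_\alpha\in G_\alpha$ represent the reflection in $\alpha$, and put $\ell_\alpha=G_\alpha o$. This is a $P_0$-invariant sphere. Its translates are called *$\alpha$-lines*, or simply *lines*. The $L$-translates of the spaces $\mathfrak g_{-\alpha}$, $\alpha\in\Theta$, span $\mathfrak g^{-1}$. Hence $\mathcal H_x$ is contained in the span of the tangent spaces of the lines through $x$.

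**Lemma 2.1.** *No line is contained in an affine chart. Let $\ell$ be an $\alpha$-line and $x\in\ell$. Suppose that $\xi$ is transverse to some point of $\ell$ but not to $x$, and put $\mathfrak u=\mathfrak n_x\cap\mathfrak n_\xi$. Then:*

- *$\mathfrak u$ is conjugate to $\mathfrak g_\alpha+\mathfrak g_{2\alpha}$;*
- *$\exp\mathfrak u$ acts simply transitively on $\ell\setminus\{x\}$, which is contained in $\mathbb A_\xi$;*
- *the subspace of $\mathfrak u$ annihilating $\mathcal H_x$ has dimension $\dim\mathfrak g_{2\alpha}$.*

*Proof.* Suppose that $\xi$ is transverse to $y\in\ell$. Move $(\ell,y)$ to $(\ell_\alpha,o)$. The group $\exp\mathfrak n_o\subset P_0$ preserves this pair, so we may also assume $\xi=o^-$. By the Bruhat decomposition of $G_\alpha$,
$$\ell_\alpha=\exp(\mathfrak g_{-\alpha}+\mathfrak g_{-2\alpha})o\ \sqcup\ \{w_\alpha o\}.$$
The first set lies in $\mathbb A_{o^-}$. The only positive roots made negative by $w_\alpha$ are the multiples of $\alpha$, so $\mathfrak n_{w_\alpha o}\cap\mathfrak n_{o^-}=\mathfrak g_{-\alpha}+\mathfrak g_{-2\alpha}$. Thus $w_\alpha o$ is the unique point of $\ell_\alpha$ not transverse to $\xi$. Applying $w_\alpha^{-1}$ gives $x=o$ and $\mathfrak u=\mathfrak g_\alpha+\mathfrak g_{2\alpha}$, and the assertions follow. ∎

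Now suppose that $X$ is a Nagano space, that is, $\deg\theta=1$. Then $\Theta=\{\alpha\}$, the root system is reduced, $\alpha$ is long, and $\mathcal H=TX$. All long roots of degree $1$ are conjugate under the Weyl group of $L$, because such a root that is dominant for $L$ is dominant, hence equal to $\theta$. Put
$$d=\dim\mathfrak g_\alpha.$$
A line is a $d$-sphere, and $G_\alpha$ acts on $\ell_\alpha$ as the Möbius group. In Lemma 2.1, $\exp\mathfrak u$ is the translation group of $\ell\setminus\{x\}\cong\mathbb R^d$.

A *long root space* is a conjugate of $\mathfrak g_\theta$, and a *long root vector* is a nonzero element of one. Since $P_0$ normalizes $\mathfrak g_\theta$, the Bruhat decomposition gives two normal forms. A pair consisting of a long root space and a point of $X$ is conjugate to $(\mathfrak g_\beta,o)$. A pair of long root spaces is conjugate to $(\mathfrak g_\theta,\mathfrak g_\beta)$. In both cases $\beta$ is a long root.

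## 3. Limits of automorphisms, and normals

In this section $X$ is arbitrary and $\Omega$ is a proper domain. Put
$$\Omega^*=\{\xi\in X^-:\Omega\subset\mathbb A_\xi\},\qquad\Omega^\circ=\{\xi\in X^-:\overline\Omega\subset\mathbb A_\xi\}.$$
Both sets are $\operatorname{Aut}(\Omega)$-invariant, and $\Omega^\circ$ is open and nonempty. Moving nontransverse pairs by elements near the identity shows that $\Omega^*$ is closed and that $\Omega^\circ$ is its interior.

The semigroup $\{g:g\Omega\subset\Omega\}$ is closed, so $\operatorname{Aut}(\Omega)$ is a closed subgroup. Let $H$ be its identity component and $\mathfrak h$ its Lie algebra.

**Lemma 3.1.** *Let $\gamma_k\to\infty$ in $\operatorname{Aut}(\Omega)$. After passing to a subsequence, there is a nonzero $Z\in\mathfrak g$, conjugate to an element of $\mathfrak a$, with the following properties. Let $Q$ be the parabolic subgroup defined by the nonnegative eigenspaces of $\operatorname{ad}Z$, and let $S\subset X$ and $S^-\subset X^-$ be its closed orbits.*

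(a) *$S$ and $S^-$ are connected analytic submanifolds, fixed pointwise by $\exp(\mathbb RZ)$. For $x\in S$, the group $Q\cap P_x$ contains a minimal parabolic subgroup.*

(b) *No point of $S$ is transverse to a point of $S^-$.*

(c) *The $\gamma_k$ converge locally uniformly on $\Omega$ and on $\Omega^\circ$ to open maps $\varphi:\Omega\to S$ and $\varphi^-:\Omega^\circ\to S^-$. Moreover $\varphi(\Omega)\subset\partial\Omega$ and $\varphi^-(\Omega^\circ)\subset\Omega^*$.*

*Proof.* By the Cartan decomposition we may assume that $\gamma_k=c_k\exp(\mu_k)b_k$, where $c_k\to c$, $b_k\to b$ and $\mu_k\in\mathfrak a$. We may also assume that, for some $I\subsetneq\Delta$, we have $\beta(\mu_k)=0$ on $I$ and $\beta(\mu_k)\to+\infty$ on $\Delta\setminus I$. Define $Z_0\in\mathfrak a$ by $\beta(Z_0)=0$ on $I$ and $\beta(Z_0)=1$ on $\Delta\setminus I$. Let $L_IN_I^\pm$ be the parabolic subgroups defined by $\pm Z_0$, and put $Z=\operatorname{Ad}(c)Z_0$.

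In any flag manifold of $G$, the closed orbit of $L_IN_I^+$ is the $L_I$-orbit of the $P_0$-fixed point. It is connected, and it is fixed pointwise by $N_I^+$, by $\exp(\mathbb RZ_0)$ and by $\exp\mu_k$. This gives (a).

Suppose that $x\in S$ and $\xi\in S^-$ are transverse. Then $\mathfrak p_x\cap\mathfrak p_\xi$ is a proper subalgebra on which $B$ is nondegenerate. It contains $Z$ and the positive eigenspaces of $\operatorname{ad}Z$, hence also the negative ones. These generate the simple algebra $\mathfrak g$, a contradiction. This proves (b).

On the open dense set $O=N_I^-L_Io$, the maps $\exp\mu_k$ converge locally uniformly to the open map $O\to L_Io$ given by $nlo\mapsto lo$. So $\gamma_k$ converges on $b^{-1}O$ to an open map to $S$.

The same reasoning applies to $\gamma_k^{-1}$ acting on $X^-$. It shows that, for generic $\zeta\in\Omega^\circ$, the points $\gamma_k^{-1}\zeta$ converge to some $\eta\in b^{-1}L_Io^-$. Since $\Omega^*$ is closed and invariant, $\eta\in\Omega^*$. Hence $\Omega\subset\mathbb A_\eta\subset b^{-1}O$, and $\varphi$ is defined on all of $\Omega$. Symmetrically, the domain of convergence in $X^-$ contains $\mathbb A_z$ for some $z\in\overline\Omega$, so it contains $\Omega^\circ$.

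Clearly $\varphi(\Omega)\subset\overline\Omega$ and $\varphi^-(\Omega^\circ)\subset\Omega^*$. By (b), $\varphi(\Omega)$ does not meet $\Omega$. ∎

It follows that point stabilizers in $\operatorname{Aut}(\Omega)$ are compact. If $\Omega$ is almost-homogeneous, then every $x\in\partial\Omega$ lies in $\varphi(\Omega)$ for some such sequence. We then call the objects in Lemma 3.1 *limit data at $x$*.

**Definition.** A *normal at $x\in\partial\Omega$* is a nonzero $u\in\mathfrak n_x=T_x^*X$ for which there is a smooth function $\rho$ near $x$ with $\rho(x)=0$, $d\rho(x)=u$ and $\{\rho>0\}\subset\Omega$.

Points with a normal are dense in $\partial\Omega$: in local coordinates, take a boundary point nearest to a given point of $\Omega$.

We use Bony's theorem [Bo, Théorème 2.1], applied to the closed set $X\setminus\Omega$. It states that *if a smooth vector field on $X$ is annihilated by every normal, then its flow preserves $\Omega$.*

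**Lemma 3.2.** *Let $\mathfrak m\subset\mathfrak g$ be the span of all normals.*

(a) *$\mathfrak h=\mathfrak m^\perp$.*

(b) *If $u$ is a normal at $x$ and $\xi\in\Omega^*$ is not transverse to $x$, then $u\in\mathfrak n_\xi$.*

*Proof.* If the curve $\exp(tY)x$ avoids $\Omega$, then $\rho$ has a local maximum along it at $t=0$, so $B(u,Y)=0$. This applies to $Y\in\mathfrak h$, and Bony's theorem gives the other inclusion in (a). It also applies to $Y\in\mathfrak p_\xi$, because then no point of the curve is transverse to $\xi$. Thus $u\in\mathfrak p_\xi^\perp=\mathfrak n_\xi$. ∎

**Lemma 3.3.** *Some normal does not annihilate $\mathcal H$.*

*Proof.* Otherwise, by Bony's theorem, $\Omega$ is invariant under the flows of all sections of $\mathcal H$. The Chow–Rashevskii theorem then gives $\Omega=X$. ∎

## 4. Proof of Theorem B(1)

Choose a normal $u$ at a point $x$ with $u|_{\mathcal H_x}\ne0$. For some $\alpha\in\Theta$, there is an $\alpha$-line $\ell$ through $x$ with $u|_{T_x\ell}\neq0$. This line meets $\Omega$.

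Take limit data at $x$. By Lemmas 3.1 and 3.2, $u\in\mathfrak n_\xi$ for all $\xi$ in the open subset $\varphi^-(\Omega^\circ)$ of $S^-$. By analyticity this holds for all $\xi\in S^-$. Hence
$$u\in\mathfrak i:=\mathfrak n_x\cap\bigcap_{\xi\in S^-}\mathfrak n_\xi.$$
The space $\mathfrak i$ is invariant under $Q\cap P_x$. After translating, we may therefore assume that $x=o$ and that $\mathfrak i$ is $P_0$-invariant. Lemma 2.1, applied to $\ell$ and any $\xi\in\varphi^-(\Omega^\circ)$, gives
$$\dim(\mathfrak i\cap\mathfrak g^{\ge2})\le\dim\mathfrak g_{2\alpha}.\tag{2}$$

Being $\mathfrak a$-invariant, $\mathfrak i$ is the sum of its intersections with the root spaces. Let $R$ be the set of roots $\beta$ with $\mathfrak i\cap\mathfrak g_\beta\ne0$. Since $u\notin\mathfrak g^{\ge2}$, the set $R$ contains a root of degree $1$. One can climb from this root to $\theta$ through roots, adding one simple root at a time. By (R), every root along the way lies in $R$.

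If $2\alpha$ is not a root, then (2) and $\theta\in R$ give $\deg\theta=1$. So $X$ is a Nagano space.

If $2\alpha$ is a root, the root system is $BC_r$ with $r\ge2$. In the usual coordinates, $\alpha=\varepsilon_r$ and $\theta=2\varepsilon_1$. Both $\theta$ and $\varepsilon_1+\varepsilon_2$ have degree at least $2$. The climb is therefore nontrivial, and its last step must start at $\varepsilon_1+\varepsilon_2$. Thus $\varepsilon_1+\varepsilon_2\in R$, and (R) with $\delta=\varepsilon_1-\varepsilon_2$ gives $\mathfrak g_\theta\subset\mathfrak i$. Then
$$\dim(\mathfrak i\cap\mathfrak g^{\ge2})>\dim\mathfrak g_\theta=\dim\mathfrak g_{2\alpha},$$
which contradicts (2). ∎

**Remark 4.1.** Let $G$ have real rank one and $\mathfrak g^2\ne0$, and let $\lambda$ be a nonzero linear form on $\mathfrak g^{-1}$. The set
$$\{\exp(Y_1+Y_2)o:\ Y_j\in\mathfrak g^{-j},\ \lambda(Y_1)>0\}$$
is a proper domain. It is homogeneous under the group generated by $\exp(\ker\lambda\oplus\mathfrak g^{-2})$ and the dilations. So Theorem B(1) fails in rank one.

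## 5. Convexity is automatic in real type

In this section $X$ is a Nagano space with $d=1$.

### The Plücker module

The algebra $\mathfrak g_{\mathbb C}$ is simple, $\mathfrak p_{\mathbb C}$ is a maximal parabolic subalgebra with abelian nilradical, and $\mathfrak g_\theta\otimes\mathbb C$ is the highest root space. Let $V_{\mathbb C}$ be the fundamental module that has a $\mathfrak p_{\mathbb C}$-stable line. It is isomorphic to its conjugate module. The resulting antilinear automorphism preserves this line, so its square is a positive scalar. Hence $V_{\mathbb C}$ has a real form $V$.

The highest weight orbits give equivariant embeddings $x\mapsto[\hat x]$ of $X$ in $\mathbb P(V)$ and $\xi\mapsto[f_\xi]$ of $X^-$ in $\mathbb P(V^*)$. The points $x$ and $\xi$ are transverse exactly when $f_\xi(\hat x)\ne0$.

The character $\chi$ of $\mathfrak g^0$ on $\mathbb R\hat o$ is a nonzero multiple of $B(E,\cdot)$. The node defining $\mathfrak p_{\mathbb C}$ has coefficient $1$ in the highest root and in its coroot, so $\chi(\theta^\vee)=1$. For every long root $\beta$, it follows that $\chi(\beta^\vee)=\deg\beta$ and that the eigenvalues of $\beta^\vee$ on $V$ lie in $\{-1,0,1\}$.

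Let $\kappa$ be the multiple of $B$ with $\kappa(e,f)=1$ for an $\mathfrak{sl}_2$-triple $(e,\theta^\vee,f)$. We regard elements of $\mathfrak g$ as operators on $V$.

**Lemma 5.1.** *Let $v$ be a long root vector.*

(a) *$v^2=0$, and*
$$vYv=\kappa(v,Y)\,v\qquad\text{for all }Y\in\mathfrak g.\tag{3}$$

(b) *$v\in\mathfrak n_x$ if and only if $\hat x\in vV$. Likewise, $v\in\mathfrak n_\xi$ if and only if $f_\xi=f\circ v$ for some $f\in V^*$.*

(c) *If $v\hat y\ne0$, then $\exp(\mathbb Rv)y\cup\{[v\hat y]\}$ is a line of $X$.*

*Proof.* We may assume that $v\in\mathfrak g_\beta$ and that the point of $X$ in question is $o$. Then $v$ maps the $(-1)$-eigenspace of $\beta^\vee$ isomorphically onto the $1$-eigenspace, and it kills the other eigenspaces. So $v^2=0$.

The $\pm2$-eigenspaces of $\operatorname{ad}\beta^\vee$ are the one-dimensional spaces $\mathfrak g_{\pm\beta}$. It follows that $[v,[v,Y]]=-2\kappa(v,Y)v$. On $V$ the left side equals $-2vYv$, which proves (3).

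The vector $\hat o$ has eigenvalue $\deg\beta$. This gives the first part of (b), and the second part is dual to it. Finally, $v\hat o\ne0$ means that $\deg\beta=-1$. In that case $\beta$ is conjugate to $-\alpha$ under $L$, and (c) follows from $\exp(tv)\hat o=\hat o+tv\hat o$. ∎

Let $\Omega$ be proper and almost-homogeneous. Given limit data, let $V_+$ and $V_-$ be the top and bottom eigenspaces of $Z$ on $V$, and let $V'$ be the sum of the eigenspaces other than $V_-$. The following facts are standard consequences of highest weight theory and of the construction in Lemma 3.1.

- $S=X\cap\mathbb P(V_+)$.
- The functionals $f_\xi$, for $\xi$ in any nonempty open subset of $S^-$, span the top eigenspace of $Z$ on $V^*$. Their common kernel is therefore $V'$.
- Suitably scaled lifts of the $\gamma_k$ converge to an endomorphism $T$ of $V$ with image $V_+$.

**Lemma 5.2.** *Take limit data at $a\in\partial\Omega$.*

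(a) *If $\zeta\in\Omega^*$ and $f_\zeta(\hat a)=0$, then $f_\zeta$ vanishes on $V_+$.*

(b) *Suppose that $a$ lies on a line meeting $\Omega$, and let $\xi\in\varphi^-(\Omega^\circ)$. Then $\mathfrak n_a\cap\mathfrak n_\xi=\mathbb Rv$ for a long root vector $v$ with $vV\subset V_+$ and $vV'=0$.*

*Proof.* (a) Write $a=\varphi(y)$ with $y\in\Omega$, so that $T\hat y\in\mathbb R\hat a$. If $f_\zeta\circ T$ were nonzero, it would represent $\lim\gamma_k^{-1}\zeta\in\Omega^*$. This is impossible, since it vanishes at $\hat y$.

(b) Let $y$ be a point of $\Omega$ on the line. By Lemma 2.1, $\mathfrak n_a\cap\mathfrak n_\xi=\mathbb Rv$ and $a=\lim_{t\to\infty}\exp(tv)y=[v\hat y]$. Since $Z$ fixes $a$ and $\xi$, we have $[Z,v]=\lambda v$ for some $\lambda$. Thus $v$ shifts the eigenvalues of $Z$ by $\lambda$.

Let $\hat y_-$ be the component of $\hat y$ in $V_-$. Then $f_\xi(\hat y_-)=f_\xi(\hat y)\ne0$. As $f_\xi$ factors through $v$, we get $v\hat y_-\ne0$. This vector is an eigencomponent of $v\hat y\in V_+$. So $\lambda$ is the difference between the top and bottom eigenvalues of $Z$, and the assertion follows. ∎

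**Proposition 5.3.** *A proper almost-homogeneous domain $\Omega$ in a Nagano space of real type is convex in every affine chart in which it is bounded.*

*Proof.* Fix a normal $u$ at a point $x$. Some line through $x$ is not tangent to the hyperplane annihilated by $u$, and this line meets $\Omega$. Put
$$\mathcal E=\{\zeta\in\Omega^*:u\in\mathfrak n_\zeta\}.$$
By Lemma 3.2(b), $\mathcal E$ consists of all the points of $\Omega^*$ that are not transverse to $x$. In this proof, $\ker u$ is the kernel of $u$ on $V$.

*Step 1: $u$ is a long root vector and $\ker u=\bigcap_{\zeta\in\mathcal E}\ker f_\zeta$.*

Take limit data at $x$. Then $\varphi^-(\Omega^\circ)\subset\mathcal E$, so the vector $v$ of Lemma 5.2(b) is a multiple of $u$. Hence $\bigcap_{\zeta\in\mathcal E}\ker f_\zeta\subset V'\subset\ker u$. The reverse inclusion follows from Lemma 5.1(b).

In particular $u\hat y\ne0$ for all $y\in\Omega$. The set
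$$F=\{[u\hat y]:y\in\Omega\}$$
is therefore a connected subset of $X$. It contains $x$, by Lemma 2.1.

*Step 2: $F\subset\overline\Omega$.*

It suffices to show that $F\cap\overline\Omega$ is open in $F$. Let $a\in F\cap\overline\Omega$. By Lemma 5.1, $u\in\mathfrak n_a$ and $a$ lies on a line meeting $\Omega$. Since $u^2=0$, every $f_\zeta$ with $\zeta\in\mathcal E$ vanishes at $\hat a$. So $a\in\partial\Omega$.

Now take limit data at $a$, and let $\xi$ and $v$ be as in Lemma 5.2(b). Lemma 5.2(a) and Step 1 give $V_+\subset\ker u$, and hence $uv=0$. Both $u$ and $v$ lie in the abelian algebra $\mathfrak n_a$, so $vu=0$ as well.

Since $f_\xi$ factors through $v$, it vanishes on $uV$, which contains $\hat x$. Thus $\xi\in\mathcal E$, and $u\in\mathfrak n_a\cap\mathfrak n_\xi=\mathbb Rv$. It follows that $uV\subset V_+$, so $F\subset S$. But $\varphi(\Omega)$ is a neighborhood of $a$ in $S$, and it is contained in $\overline\Omega$. This proves openness.

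*Step 3: supporting hyperplanes.*

Let $\eta\in\Omega^\circ$. By Step 2, $f_\eta(u\hat y)\ne0$ for all $y\in\Omega$. We may assume $(x,\eta)=(o,o^-)$ and write $y=\exp(Y)o$ with $Y\in\mathfrak g^{-1}$. Comparing eigenvalues of $E$ gives
$$f_\eta(u\exp(Y)\hat o)=f_\eta(uY\hat o)=\chi([u,Y])\,f_\eta(\hat o).$$
The right side is a nonzero constant times $B(E,[u,Y])=B(u,Y)$. Thus $\Omega$ misses an affine hyperplane of $\mathbb A_\eta$ through $x$. Being connected, $\Omega$ lies on one side of it.

The convex hull of $\Omega$ in $\mathbb A_\eta$ is open, and we have shown that it contains no point with a normal. By density it misses $\partial\Omega$. Being connected, it equals $\Omega$. ∎

## 6. Convex domains: translations

From now on, $\Omega$ is almost-homogeneous, and it is bounded and convex in a chart $\mathbb A_{\xi_0}$. By Theorem B(1), either $X$ is a Nagano space or $G$ has rank one. In both cases the nilradicals are at most two-step nilpotent. Exponential coordinates therefore give each chart an affine structure that does not depend on the origin, and $G$ maps charts to charts affinely.

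**Lemma 6.1.** *For each $x\in\partial\Omega$ there is a point $\xi\in\Omega^*$, not transverse to $x$, such that $\Omega$ is a convex subset of $\mathbb A_\xi$.*

*Proof.* Take limit data at $x$ and put $\xi=\varphi^-(\xi_0)$. Choose $g_k\to1$ with $g_k\gamma_k\xi_0=\xi$. Then $g_k\Omega=g_k\gamma_k\Omega$ is convex in $\mathbb A_\xi$.

Let $z=(1-t)y+ty'$ in $\mathbb A_\xi$, where $y,y'\in\Omega$ and $0\le t\le 1$. For large $k$, the set $g_k\Omega$ contains fixed neighborhoods of $y$ and $y'$, and hence a fixed neighborhood of $z$. So $g_kz\in g_k\Omega$ for large $k$, which means that $z\in\Omega$. ∎

Recall that an open convex set containing a half-line is mapped into itself by the translations in that direction.

**Proposition 6.2.** *$X$ is a Nagano space.*

*Proof.* Otherwise $G$ has rank one and $\mathfrak g^2\ne0$. Then $X^-=X$, and two points are transverse exactly when they are distinct. By Lemma 3.3 we may assume that there is a normal $u$ at $o$ that does not annihilate $\mathfrak g^{-1}$. By Lemma 6.1, $\Omega$ is convex in $X\setminus\{o\}=\exp(\mathfrak g^1+\mathfrak g^2)o^-$.

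Choose $e\in\mathfrak g^2$ and $f\in\mathfrak g^{-2}$ belonging to an $\mathfrak{sl}_2$-triple. The corresponding orbit of $o$ is the smooth circle $C_0=\{o\}\cup\exp(\mathbb Re)o^-$, with tangent vector $f$ at $o$.

For $Y\in\mathfrak g^1$, the circle $C_Y=\exp(Y)C_0$ consists of $o$ and the affine line $\exp(Y+\mathbb Re)o^-$. Its tangent vector at $o$ is $f+[Y,f]$. Put
$$\lambda(Y)=B(u,f+[Y,f]).$$
By (R), $[\mathfrak g^1,f]=\mathfrak g^{-1}$. So $\lambda$ is a nonconstant affine function, and it takes both signs.

When $\lambda(Y)\ne0$, one end of the affine line $C_Y\setminus\{o\}$ lies in $\Omega$, and opposite signs give opposite ends. Hence $\Omega$ contains half-lines in both directions $\pm e$, and it is invariant under translation by $\mathbb Re$. Therefore $C_Y\setminus\{o\}\subset\Omega$ whenever $\lambda(Y)\ne0$.

On the other hand, $\Omega$ has a supporting hyperplane at $o$ in $\mathbb A_{\xi_0}$, and its conormal must be proportional to $u$. If $\lambda(Y)\neq0$, then $C_Y$ crosses this hyperplane. This is a contradiction. ∎

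Define
$$W=\{Y\in\mathfrak g:\exp(tY)\Omega\subset\Omega\text{ for all }t\ge0\}.$$
This is a closed cone, and it is convex by the Lie–Trotter formula. It is $\operatorname{Ad}(H)$-invariant, and $W\cap(-W)=\mathfrak h$.

**Lemma 6.3.** (a) *$\mathfrak h$ contains no long root space.*

(b) *Every normal $u$ at a point $x$ lies in a long root space $\mathfrak u=\mathfrak n_x\cap\mathfrak n_\xi$, with $\xi\in\Omega^*$, such that $W$ contains a closed half-space of $\mathfrak u$. In particular $\dim(\mathfrak u\cap\mathfrak h)=d-1$.*

*Proof.* (a) After translating $\Omega$, suppose that $\mathfrak g_{-\alpha}\subset\mathfrak h$. Every orbit of $\exp\mathfrak g_{-\alpha}$ in the dense set $\mathbb A_{o^-}$ is a line minus a point. So $\overline\Omega$ contains a line. This contradicts properness, by Lemma 2.1.

(b) Take $\xi$ from Lemma 6.1, and take a line $\ell$ through $x$ with $u|_{T_x\ell}\ne0$. By Lemmas 2.1 and 3.2, $\mathfrak u$ is a long root space containing $u$, and $\ell\setminus\{x\}$ is an affine subspace of $\mathbb A_\xi$ with direction $\mathfrak u$.

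The set $\Omega\cap\ell$ contains a small round ball with $x$ on its boundary. In $\ell\setminus\{x\}\cong\mathbb R^d$, this ball is a half-space. Since $\Omega$ is convex in $\mathbb A_\xi$, the corresponding closed half-space of $\mathfrak u$ lies in $W$. ∎

## 7. Brackets of normals

**Proposition 7.1.** *If $X$ is not a real projective space, then $[\mathfrak m,\mathfrak m]\subset\mathfrak h$.*

### Proof when $d=1$

By Lemma 3.2(a), we must show that
$$c:=\kappa(u,[v,w])$$
vanishes for all normals $u,v,w$. Changing signs does not affect this, so by Lemma 6.3 we may assume $u,v,w\in W$.

Normalize the lifts of points $y\in\Omega$ by $f_{\xi_0}(\hat y)=1$, and let $C\subset V$ be the closed convex cone they generate. It is pointed, because $\overline\Omega$ is compact in $\mathbb A_{\xi_0}$. It spans $V$, because $V$ is irreducible and $\Omega$ is open.

For $y\in\Omega$ and $t\ge0$, the vector $\hat y+tu\hat y$ lies over a point of $\Omega$. So $f_{\xi_0}$ stays positive on it, and it lies in $C$. Letting $t\to\infty$ gives $uC\subset C$. The same holds for $v$ and $w$.

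Since $uvu=\kappa(u,v)u$, it follows that $\kappa(u,v)\ge0$, and likewise for the other pairs. Thus
$$p:=\kappa(u,v)\,\kappa(v,w)\,\kappa(w,u)\ge0.$$

Let $A$ and $A'$ be the restrictions of $uvw$ and $uwv$ to $uV$. Both preserve $C\cap uV$, which is a closed pointed convex cone spanning $uV$. By (3),
$$(uvw-uwv)u=u[v,w]u=cu$$
and
$$(uvw)(uwv)u=\kappa(w,u)\,uvwvu=\kappa(w,u)\kappa(v,w)\,uvu=pu.$$
Hence $A=A'+c$ and $AA'=p$, so that
$$A'^2+cA'-p=0.$$

Suppose that $c\ne0$. Exchanging $v$ and $w$ if necessary, assume $c>0$. The roots of this quadratic are
$$\lambda_\pm=\tfrac12\left(-c\pm\sqrt{c^2+4p}\right),\qquad\text{with }-\lambda_->\lambda_+\ge0.$$
By the Perron–Frobenius theorem for cones [Bi], an operator preserving a closed pointed convex cone with nonempty interior has its spectral radius as an eigenvalue. So $\lambda_-$ is not an eigenvalue of $A'$, and $A'$ is the scalar $\lambda_+$. Consequently
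$$\operatorname{tr}_V(uvw+uwv)=\sqrt{c^2+4p}\;\dim uV>0.\tag{4}$$

The left side of (4) is an invariant symmetric trilinear form on $\mathfrak g$. The only complex simple Lie algebras with a nonzero cubic invariant are $\mathfrak{sl}_n(\mathbb C)$, $n\ge3$. So $\mathfrak g_{\mathbb C}=\mathfrak{sl}_n(\mathbb C)$ and $V_{\mathbb C}=\Lambda^k\mathbb C^n$ for some $k$.

On $\mathbb C^n$ the operators $u,v,w$ have rank one, and $\kappa$ is the trace form. Put $t_1=\operatorname{tr}_{\mathbb C^n}(uvw)$ and $t_2=\operatorname{tr}_{\mathbb C^n}(uwv)$. Then $c=t_1-t_2$ and $p=t_1t_2$, so $c^2+4p=(t_1+t_2)^2$.

Under $\mathfrak{sl}_3\subset\mathfrak{sl}_n$, the module $\Lambda^k\mathbb C^n$ is the sum of a trivial module, $a=\binom{n-3}{k-1}$ copies of $\mathbb C^3$, and $b=\binom{n-3}{k-2}$ copies of its dual. The cubic invariant of $\mathfrak{sl}_n$ is unique up to scale, so restriction to $\mathfrak{sl}_3$ gives
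$$\operatorname{tr}_V(uvw+uwv)=(a-b)(t_1+t_2),\qquad\dim uV=a+b.$$
Now (4) forces $|a-b|=a+b$, that is, $k=1$ or $k=n-1$. Then $\dim V=n$, so $\mathfrak g=\mathfrak{sl}(V)$ and $X=\mathbb P(V)$. This case was excluded. ∎

### Proof when $d\ge2$

Let $u,v$ be normals, with long root spaces $\mathfrak u,\mathfrak v$ as in Lemma 6.3. We may assume $\mathfrak u=\mathfrak g_\theta$ and $\mathfrak v=\mathfrak g_\beta$, with $\beta$ long. If $\langle\beta,\theta^\vee\rangle\ge0$, then $[u,v]=0$.

Suppose that $\langle\beta,\theta^\vee\rangle=-1$, so that $\theta+\beta$ is a long root. Choose a nonzero $Y\in\mathfrak u\cap\mathfrak h$. For $Y'\in\mathfrak v\cap W$ and all real $t$,
$$Y'+t[Y,Y']=\operatorname{Ad}(\exp tY)Y'\in W.$$
Letting $t\to\pm\infty$ gives $[Y,Y']\in\mathfrak h$. Such elements $Y'$ span $\mathfrak v$, so (R) gives $\mathfrak g_{\theta+\beta}\subset\mathfrak h$. This contradicts Lemma 6.3(a).

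There remains the case $\beta=-\theta$. Then $\mathfrak u$ and $\mathfrak v$ generate the conformal algebra $\mathfrak{so}(d+1,1)$. There are isomorphisms $a\mapsto a^+$ and $a\mapsto a^-$ from $\mathbb R^d$ to $\mathfrak u$ and $\mathfrak v$ such that $B(a^+,b^-)$ is a nonzero constant times $a\cdot b$, and
$$[[a^+,b^-],a^+]=\big(2(a\cdot b)a-|a|^2b\big)^+,\qquad[a^+,a^-]=|a|^2D,$$
where $D$ generates the dilations.

The spaces $\mathfrak u\cap\mathfrak h$ and $\mathfrak v\cap\mathfrak h$ correspond to hyperplanes $\Pi^+,\Pi^-\subset\mathbb R^d$. Taking $0\ne a\in\Pi^+$ and $b\in\Pi^-$ in the first formula shows that $b\in\Pi^+$. So $\Pi^+=\Pi^-$, and the second formula gives $D\in\mathfrak h$.

Since $u$ and $v$ are orthogonal to $\mathfrak h$, both correspond to vectors perpendicular to this hyperplane. Hence $[u,v]\in\mathbb RD\subset\mathfrak h$. ∎

## 8. Homogeneity and symmetry

We now complete the proof of Theorem A. We know that $X$ is a Nagano space and that
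$$\mathfrak m=\mathfrak h^\perp,\qquad[\mathfrak h,\mathfrak m]\subset\mathfrak m,\qquad[\mathfrak m,\mathfrak m]\subset\mathfrak h.\tag{5}$$

**Step 1: $H$ is transitive on $\Omega$.**

Let $y\in\Omega$, and let $\ell$ be a line through $y$. The tangent spaces of such lines span $T_yX$, and $\Omega$ is connected. So it suffices to show that $T_y\ell$ is tangent to the orbit $Hy$. By Lemma 2.1, $\Omega\cap\ell$ is not dense in $\ell$. It therefore has two distinct boundary points $x_1,x_2$ in $\ell$.

Approximate $x_i$ by points with normals, and pass to a limit of the points $\xi$ and spaces $\mathfrak u$ of Lemma 6.3. We obtain $\xi_i\in\Omega^*$ and a $d$-dimensional space $\mathfrak u_i\subset\mathfrak n_{x_i}\cap\mathfrak n_{\xi_i}$ with
$$\mathfrak u_i\cap\mathfrak m\ne0,\qquad\dim(\mathfrak u_i\cap\mathfrak h)\ge d-1.$$
By Lemma 2.1, $\exp\mathfrak u_i$ is the translation group of $\ell\setminus\{x_i\}$.

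If $d=1$, then $\mathfrak u_i\subset\mathfrak m$, so $[\mathfrak u_1,\mathfrak u_2]\subset\mathfrak h$. This bracket acts on the projective line $\ell$ by a vector field that vanishes only at $x_1$ and $x_2$. Its value at $y$ spans $T_y\ell$.

If $d\ge2$, the orbit of $y$ under $\exp(\mathfrak u_i\cap\mathfrak h)$ is $\Sigma_i\setminus\{x_i\}$, where $\Sigma_i\subset\ell$ is a round hypersphere through $x_i$ and $y$. Suppose that the orbit of $y$ under the stabilizer of $\ell$ in $H$ has dimension $d-1$. Then $\Sigma_1$ and $\Sigma_2$ share an open piece, so they coincide. This gives $x_2\in\Sigma_1\setminus\{x_1\}\subset\Omega$, a contradiction. So that orbit has dimension $d$.

This already proves Conjecture 1.

**Step 2: construction of a symmetry.**

Fix $y\in\Omega$. For $\eta\in\mathbb A_y$, let $E_\eta\in\mathfrak p_y\cap\mathfrak p_\eta$ be the grading element that acts by $1$ on $\mathfrak n_y$ and by $-1$ on $\mathfrak n_\eta$. The map $\eta\mapsto E_\eta$ is an affine isomorphism from $\mathbb A_y$ onto a coset of $\mathfrak n_y$.

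For $Y\in\mathfrak p_y$ we have $B(E_\eta,Y)=2\operatorname{tr}(\operatorname{ad}Y|_{\mathfrak n_y})$. This vanishes on $\mathfrak h\cap\mathfrak p_y$, because the stabilizer of $y$ in $H$ is compact. So $B(E_\eta,\cdot)$ descends to $\mathfrak h/(\mathfrak h\cap\mathfrak p_y)=T_yX$, where it is represented by an element of $\mathfrak n_y$. Subtracting that element from $E_\eta$, we find $\xi\in\mathbb A_y$ with $E_\xi\in\mathfrak h^\perp=\mathfrak m$.

After translating, assume $(y,\xi)=(o,o^-)$, so that $E\in\mathfrak m$. By (5), the operator $(\operatorname{ad}E)^2$ preserves $\mathfrak h$ and $\mathfrak m$. Hence so does the automorphism
$$s=1-2(\operatorname{ad}E)^2,$$
which acts by $(-1)^j$ on $\mathfrak g^j$. It acts on $X$ and $X^-$, and it is the map $Y\mapsto-Y$ in the charts $\mathbb A_\xi\cong\mathfrak g^{-1}$ and $\mathbb A_y\cong\mathfrak g^1$. It preserves $\Omega=Hy$, and therefore also $W$.

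**Step 3: $\Omega$ is bounded in $\mathbb A_\xi$.**

The set $\Xi=\{\eta\in\mathbb A_y:E_\eta\in W\}$ is convex and $s$-invariant. In the chart $\mathbb A_{\xi_0}$, the vector field of $E_{\xi_0}$ is $z\mapsto y-z$. This field, and every field close to it, points strictly into the bounded convex set $\Omega$ along its boundary. So $\Xi$ contains a neighborhood of $\xi_0$. It follows that the center of symmetry $\xi$ is an interior point of $\Xi$.

If $\eta\in\Xi$, then $\exp(-tE_\eta)\Omega^*\subset\Omega^*$ for $t\ge0$. Also $\exp(-tE_\eta)\xi_0\to\eta$ as $t\to\infty$. Thus $\Xi\subset\Omega^*$, and so $\xi\in\Omega^\circ$.

**Step 4: identification of $\mathfrak h$.**

Since $s\mathfrak h=\mathfrak h$, we can write
$$\mathfrak h=\mathfrak k\oplus\mathfrak q,\qquad\mathfrak k=\mathfrak h\cap\mathfrak g^0,\qquad\mathfrak q=\mathfrak h\cap(\mathfrak g^{-1}\oplus\mathfrak g^1).$$
Compactness of the stabilizer gives $\mathfrak h\cap\mathfrak g^1=0$ and shows that $B$ is negative definite on $\mathfrak k$. Step 3 gives $\mathfrak h\cap\mathfrak g^{-1}=0$. By transitivity, $\mathfrak q$ is then the graph of an isomorphism $\mathfrak g^{-1}\to\mathfrak g^1$. Hence
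$$\mathfrak g^{-1}\oplus\mathfrak g^1=\mathfrak q\oplus[E,\mathfrak q],\qquad[E,\mathfrak q]\subset\mathfrak m.$$

The subalgebra $\mathfrak h+\mathfrak m$ contains $\mathfrak g^{\pm1}$, so it equals $\mathfrak g$. The sum is direct, by dimension. By (5), the map $\tau$ equal to $1$ on $\mathfrak h$ and $-1$ on $\mathfrak m$ is an automorphism, and it commutes with $s$. Put $\sigma=\tau s$. Then
$$\sigma E=-E,\qquad\mathfrak g^\sigma=\mathfrak k\oplus[E,\mathfrak q],$$
and $\mathfrak h$ is given by formula (1). It remains to show that $\sigma$ is a Cartan involution.

By Cartan's fixed point theorem there is a Cartan involution $\sigma_0$ commuting with $\tau$ and $s$. It preserves $\mathfrak q$. Suppose that it fixes a nonzero $Y\in\mathfrak q$. The closure of $\exp(\mathbb RY)$ is then a torus in $H$, on which $s$ acts by inversion and which does not fix $y$. This torus contains an element $g$ with $gy\ne y$ and $g^2y=y$. Then $s(gy)=g^{-1}y=gy$. But $y$ is the only fixed point of $s$ in $\mathbb A_\xi\supset\Omega$, a contradiction.

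So $\sigma_0=-1$ on $\mathfrak q$, and $B$ is positive definite there. For $Y\in\mathfrak q$ we have $B([E,Y],[E,Y])=-B(Y,Y)$, so $B$ is negative definite on $\mathfrak g^\sigma$. The $(-1)$-eigenspace of $\sigma_0$ is $\sigma$-invariant and meets $\mathfrak g^\sigma$ trivially, so $\sigma=\sigma_0$ on it. This eigenspace generates $\mathfrak g$. Therefore $\sigma=\sigma_0$, and $\Omega=Ho$ is a standard domain. This proves Theorem A. ∎

**Proof of Theorem B(2).** By Proposition 5.3, $\Omega$ is convex. Now apply Theorem A. ∎

**Proof of Corollary C.** The developing image $\Omega$ is a proper domain on which the holonomy group acts cocompactly, so Theorem B applies. In real type, $\Omega$ is a standard domain. It is then simply connected and carries an $\operatorname{Aut}(\Omega)$-invariant Riemannian metric. The pulled-back metric on $\widetilde M$ is complete, because $M$ is closed. So the developing map is a covering of $\Omega$, and hence a diffeomorphism. ∎
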